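\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{a4wide,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Zero-one laws on manifolds with prime constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11J83, 11K60, 11L07, 11N36}

\begin{abstract}
We prove Gallagher's multiplicative zero-one law, with prime numerators and denominator, on every smooth nondegenerate submanifold of $\R^n$. We also prove the corresponding weighted Khintchine theorem for a range of weights.
\end{abstract}
\maketitle

\section{Introduction}

\subsection*{Approximation by quotients of primes}
Harman \cite{Harman} found the form that Khintchine's theorem takes when numerator and denominator are prime. For non-increasing $\psi$, the inequality $|p\alpha-r|<\psi(p)$ has infinitely many solutions in primes for almost all or almost no $\alpha>0$, according as
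\begin{equation}\label{harman}
\sum_{q\ge2}\frac{\psi(q)}{(\log q)^2}
\end{equation}
diverges or converges. Jones \cite{Jones} treated simultaneous approximation in $\R^n$. The study of dependent quantities began with the following result \cite{HJ}.

\begin{theorem}[Harman--Jones]\label{HJ}
Fix $\tau>1$ and $\eps>0$. For almost every $\alpha>0$, both $p\alpha-r$ and $p\alpha^\tau-q$ lie in $(0,p^{-3/16+\eps})$ for infinitely many triples of primes $p,q,r$.
\end{theorem}

Baier and Ghosh \cite{BG} obtained the exponent $1/5$ on lines of irrational slope, with one of the two numerators prime; see \cite{BG2,Jiang} for later work on lines. These exponents miss the expected value $1/2$. At the end of \cite{BG} the problem is raised of proving theorems of Khintchine type, that is, exact zero-one laws, on manifolds and with such restrictions.

\subsection*{Zero-one laws on manifolds}
A smooth submanifold of $\R^n$ is \emph{nondegenerate} if, at almost every point, the partial derivatives of positive order of a local parametrisation span $\R^n$ \cite{KM}. When the rationals are unrestricted, Khintchine's theorem is known on these manifolds, even with weights \cite{Ber,BY,BDY}. Its multiplicative counterpart is Gallagher's theorem \cite{Gal}, which concerns the product of the $n$ errors. The convergence half of that theorem was extended to nondegenerate manifolds in \cite{BDY,CSTY}. Its divergence half was recently proved for planar curves by Datta and Jana \cite{DJ}, after work of Chow and Yang on lines \cite{CY} and of Chow and Yu on certain hypersurfaces (see \cite{DJ}). For restricted denominators there are convergence results under curvature conditions \cite{BVVZ}.

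In this paper we prove both halves of Gallagher's theorem with prime constraints, in every dimension and on every smooth nondegenerate manifold. Let $n\ge2$ and let $\mathcal M\subset(0,\infty)^n$ be a nondegenerate $C^\infty$ submanifold. Fix any $S\subseteq\{1,\dots,n\}$ and put $s=|S|+1$. We call $(q,a_1,\dots,a_n)\in\Z^{n+1}$ \emph{$S$-prime} if $q$ and all $a_i$ with $i\in S$ are primes.

\begin{theorem}\label{mult}
Let $\psi:\N\to(0,1)$ be non-increasing. For almost every $y\in\mathcal M$, the system
\[
\prod_{i=1}^n|qy_i-a_i|<\psi(q),\qquad \max_i|qy_i-a_i|<1
\]
has infinitely many $S$-prime solutions if
\[
\sum_{q\ge2}\psi(q)(\log q)^{n-1-s}
\]
diverges, and finitely many if it converges. In the first case one may also require $qy_i-a_i>0$ for all $i$.
\end{theorem}

When all $n+1$ variables are prime, the series is Harman's series \eqref{harman}, whatever $n$ and $\mathcal M$ may be. For example, for almost every $\alpha>0$ there are infinitely many tuples of primes with $0<p\alpha^i-p_i<1$ and
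\[
(p\alpha-p_1)(p\alpha^2-p_2)\cdots(p\alpha^n-p_n)<\frac{\log p}{p},
\]
and $\log p$ cannot be replaced by $(\log p)^{1-\eps}$. The same is true on the curve $(\alpha,\alpha^\tau)$, where Theorem \ref{HJ} bounds the product by $p^{-3/8+\eps}$. Our second result controls the errors individually.

\begin{theorem}\label{weighted}
There is $c_0=c_0(n)>0$ with the following property. Let $\psi_1,\dots,\psi_n:\N\to(0,1)$ be non-increasing, and consider
\begin{equation}\label{wseries}
\sum_{q\ge2}\frac{\psi_1(q)\cdots\psi_n(q)}{(\log q)^s}.
\end{equation}

(i) If \eqref{wseries} converges, then for almost every $y\in\mathcal M$ the system $|qy_i-a_i|<\psi_i(q)$, $1\le i\le n$, has finitely many $S$-prime solutions.

(ii) Suppose that \eqref{wseries} diverges, and that $q^{-c_0}\le\psi_2(q)\cdots\psi_n(q)\le q^{-\eps}$ for some $\eps>0$ and all large $q$. Then for almost every $y\in\mathcal M$ the system $0<qy_i-a_i<\psi_i(q)$, $1\le i\le n$, has infinitely many $S$-prime solutions.
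\end{theorem}

Thus for small $\theta>0$ the bounds in Theorem \ref{HJ} can be replaced by $p^{-1+\theta}(\log p)^2$ and $p^{-\theta}$, and the power of the logarithm is best possible. Part (ii) does not reach the case $\psi_1=\dots=\psi_n$, so it does not contain Theorem \ref{HJ}.

Like \cite{HJ,BG}, we combine a lower bound for a first moment with sieve upper bounds. As in \cite{CY,DJ}, it is enough for the multiplicative problem to use approximations in which one error is much smaller than the others. For the first moment we adapt the Cauchy--Schwarz argument of Green and Tao \cite{GT}, which Walker \cite{Wal} applied to linear inequalities, to the tangent planes of the cone over a curve. The rotation of these planes leads to ordinary Gowers norms on short intervals, in the spirit of \cite{TZ}, and those norms were bounded in \cite{MRSTT}. For the second moment we use linearisation and quantitative nondivergence \cite{BKM} in the manner of \cite{BY,BDY}, together with Kloosterman sums.

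In \S2 we reduce both theorems to three estimates, which are proved in \S\S3, 4 and 5. Some open questions follow in \S6. We write $e(x)=e^{2\pi ix}$, $\|x\|$ for the distance from $x$ to $\Z$, and $|E|$ for the measure of a set $E\subset\R^d$.

\section{A metrical reduction}

\subsection{Passage to curves}
Let $f=(f_1,\dots,f_n)$ be smooth near a compact interval $I$, and put $f_0=1$. We call $f$ \emph{standard} if, everywhere on $I$, the $f_i$ are positive, the Wronskian of $f_0,\dots,f_n$ is non-zero, and $(f_j/f_i)'\ne0$ for $0\le i<j\le n$. This property survives reparametrisation and permutation of the homogeneous coordinates $(f_0:\dots:f_n)$.

It suffices to prove our theorems for standard curves. To see this, let $F$ be a local parametrisation of $\mathcal M$ in $d$ variables. Let $\Omega$ be the open set of points at which the Wronskian of $(1,F)$ along some smooth curve is non-zero. Suppose that the derivatives of $F$ of orders $1,\dots,l$ span $\R^n$ at $x$. As in the usual fibering argument, put
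\[
\Gamma(u)=\big(u^{(l+1)^d+(l+1)^{i-1}}\big)_{1\le i\le d}.
\]
Substituting $\Gamma(u)$ turns the monomials of degree at most $l$ into distinct powers of $u$, and all other monomials into higher powers. Hence the components of $(1,F(x+\Gamma(u)))$ have linearly independent Taylor series. Their Wronskian therefore has a non-zero Taylor series, and $x+\Gamma(u)\in\Omega$ for all small $u\ne0$. If $Z$ is a bounded measurable set of such points $x$ outside $\Omega$, then $|Z\cap(Z-\Gamma(u))|$ tends to $0$ as $u\to 0$ by dominated convergence, and to $|Z|$ by continuity of translation. So $\Omega$ has full measure.

Each point of $\Omega$ has a neighbourhood foliated by translates of a curve, with non-zero Wronskian along each leaf. On a leaf, non-trivial linear combinations of $f_0,\dots,f_n$ vanish to finite order, so the zeros of $(f_j/f_i)'$ are isolated. Fubini's theorem completes the reduction.

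From now on $f$ is standard and $f_1(x)=x$. We may assume that $I$ contains no integer. For $v=(v_0,\dots,v_n)$ with $v_1/v_0\in I$ we put
\[
F_j(v)=v_0f_j(v_1/v_0)-v_j\qquad(2\le j\le n).
\]

\subsection{Three estimates}
Set
\[
\gamma=\frac1{200n},\qquad \kappa=\frac{\gamma}{4(n+1)(2n-1)},
\]
and let $c>0$ be sufficiently small in terms of $n$. In exponents, $O(c)$ denotes a quantity bounded by $c$ times a constant depending only on $n$.

A \emph{box} is a tuple $B=(Q;\delta_1,\dots,\delta_n)$ with $Q=2^t$, $t\in\N$, and $0<\delta_i\le1$. We write
\[
H(B)=Q\delta_1\cdots\delta_n,\qquad m(B)=H(B)t^{-s}.
\]
Let $M_B(x)$ be the number of $S$-prime points with $Q<q\le2Q$ and $|qf_i(x)-a_i|\le\delta_i$ for all $i$. Fix $0<\eps\le c$. We call $B$ \emph{skew} if $\delta_2,\dots,\delta_n$ are powers of $2$ and
\[
Q^{-c}\le\delta_2\cdots\delta_n\le Q^{-\eps},\qquad t^{-n-1}\le H(B)\le t^{n+1}.
\]
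For large $Q$ this implies
\begin{equation}\label{delta1}
Q^{-1+\eps/2}\le\delta_1\le Q^{-1+2c}.
\end{equation}

Let $J$ be a closed interval in the interior of $I$. For skew $B$ let $V_B$ be the set of $S$-prime points $v=(q,a_1,\dots,a_n)$ with
\[
Q<q\le2Q,\qquad a_1/q\in J,\qquad \tfrac12\delta_j<F_j(v)<\tfrac34\delta_j\quad(2\le j\le n).
\]
The fraction $a_1/q$ is reduced, since $q$ is prime and $J$ contains no integer. It determines $v$, $Q$ and $\delta_2,\dots,\delta_n$. Put
\[
E_v=\Big(\frac{a_1}q,\frac{a_1}q+\frac{\delta_1}{2Q}\Big),\qquad N_B=\sum_{v\in V_B}1_{E_v}.
\]
For $x\in E_v$ we have $qf_j(x)-a_j=F_j(v)+O(\delta_1)$. So, for large $Q$,
\begin{equation}\label{inbox}
0<qf_i(x)-a_i<\delta_i\qquad(x\in E_v,\ 1\le i\le n),
\end{equation}
and in particular $N_B\le M_B$.

\begin{theorem}\label{three}
The following hold when $Q$ is large in terms of $f,\eps$ and $J$. The implied constants do not depend on $J$.

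(i) If $B$ is skew, then $\int N_B\gg|J|\,m(B)$.

(ii) If $B$ is any box with $H(B)\ge t^{-n-1}$, then there is a set $Z_B\subset I$ with $|Z_B|\ll Q^{-\kappa}$ such that
\[
\int_{K\setminus Z_B}M_B\ll|K|\,m(B)
\]
for every interval $K\subseteq I$ with $|K|\ge Q^{\gamma/2-1}\min_i\delta_i$.

(iii) If $B$ and $B'$ are skew and $Q\le Q'\le Q^{1+\gamma}$, then
\[
\sum_{\substack{v\in V_B,\ v'\in V_{B'}\\ v\ne v'}}|E_v\cap E_{v'}|\ll|J|\,m(B)m(B').
\]
\end{theorem}

\subsection{Deduction of the convergence statements}
By (ii) with $K=I$, the set where $M_B\ge1$ has measure $O(m(B)+Q^{-\kappa})$. For Theorem \ref{weighted}(i), take $\delta_i=\psi_i(Q)$. If $H(B)<t^{-n-1}$, enlarge the $\delta_i$ until equality holds. The measures are then summable over $t$, and the Borel--Cantelli lemma applies.

For Theorem \ref{mult}, let $Y$ be the least power of $2$ with $Y\ge2^n\psi(Q)+Q^{-1}t^{-n-1}$. Then $Y\le1$ for large $Q$. Given a solution with $Q<q\le2Q$, we can bound its errors by powers of two $\delta_i\le1$ with product $Y$. There are $O(t^{n-1})$ such boxes, and
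\[
\sum_tt^{n-1}\big(QYt^{-s}+Q^{-\kappa}\big)<\infty .
\]
The Borel--Cantelli lemma applies again.

\subsection{Deduction of the divergence statements}
We first choose a family of skew boxes with distinct tuples $(Q,\delta_2,\dots,\delta_n)$ and $\sum m(B)=\infty$.

For Theorem \ref{mult}, take all tuples of powers of two $\delta_2,\dots,\delta_n\le1$ with product in $[Q^{-c},Q^{-c/2}]$. There are $\gg t^{n-1}$ of them. Define $\delta_1$ by $H(B)=\min(Q\psi(2Q),t^{n+1})$.

For Theorem \ref{weighted}(ii), put $c_0=c/2$. For $j\ge2$ let $\delta_j$ be the largest power of $2$ not exceeding $\psi_j(2Q)$. Take $\delta_1\le\psi_1(2Q)$ as large as the condition $H(B)\le t^{n+1}$ allows.

In both cases $\sum m(B)$ diverges, by monotonicity. We discard the boxes with $H(B)<t^{-n-1}$, whose contribution is finite. By \eqref{inbox}, it remains to show that almost every $x$ lies in infinitely many of the intervals $E_v$.

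Fix $J$, and take a finite subfamily with all $Q$ large and $\Sigma:=\sum m(B)\ge1$. Put
\[
X=\sum_BN_B1_{I\setminus Z_B}.
\]
The spacing of reduced fractions and \eqref{delta1} give $N_B\ll1+Q\delta_1\ll Q^{2c}$. Hence $\int_{Z_B}N_B\ll Q^{2c-\kappa}=o(m(B))$, and (i) yields
\begin{equation}\label{first}
\int X\ge\frac12\sum_B\int N_B\gg|J|\Sigma .
\end{equation}
Now expand $\int X^2$. The pairs with $Q\le Q'\le Q^{1+\gamma}$ contribute $O(|J|\Sigma^2+\sum_B\int N_B)$, by (iii). If $Q'>Q^{1+\gamma}$ and $v\in V_B$, then \eqref{delta1} gives
\[
|E_v|\ge Q^{-2}\ge Q'^{-2+\gamma}\ge Q'^{\gamma/2-1}\delta_1'.
\]
So (ii) applies to $B'$ with $K=E_v$, and these pairs contribute $O(\Sigma\sum_B\int N_B)$. In view of \eqref{first}, we get $\int X^2\ll\Sigma\int X$. By the Cauchy--Schwarz inequality, $X>0$ on a set of measure $\gg|J|$.

The subfamily may begin arbitrarily late. Therefore the points with infinitely many solutions occupy a fixed positive proportion of every $J$. By Lebesgue's density theorem they have full measure. It remains to prove Theorem \ref{three}.

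\section{Proof of Theorem \ref{three}(i)}

\subsection{Reduction to a weighted count}
We call $\Phi:\R^{n+1}\to[0,\infty)$ a \emph{cone weight} if
\[
\Phi(v)=\Psi\big(v_0/Q,\,v_1/v_0,\,F_2(v),\dots,F_n(v)\big),
\]
where $\Psi$ is smooth and supported in a fixed compact subset of $(0,\infty)\times\operatorname{int}(I)\times\R^{n-1}$, and
\begin{equation}\label{cone}
\partial^\alpha\Psi\ll_\alpha Q^{c|\alpha|},\qquad \int\Phi\gg Q^{2-c},\qquad \int_{v_i=y}\Phi\ll\frac1Q\int\Phi
\end{equation}
for all $\alpha$, all $0\le i\le n$ and all real $y$. Here $\Psi$ may depend on $Q$. Let $\Lambda'(m)$ be $\log m$ if $m$ is prime, and $0$ otherwise.

\begin{proposition}\label{count}
For $T\subseteq\{0,\dots,n\}$ we have, as $Q\to\infty$,
\[
\sum_{v\in\Z^{n+1}}\Phi(v)\prod_{i\in T}\Lambda'(v_i)=(1+o(1))\int\Phi,
\]
uniformly for cone weights with given support and constants.
\end{proposition}

To deduce Theorem \ref{three}(i), take $T=S\cup\{0\}$ and
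\[
\Psi(u,x,F_2,\dots,F_n)=\chi_1(u)\chi_2(x)\prod_{j\ge2}\chi_3(F_j/\delta_j).
\]
Here $\chi_1,\chi_2,\chi_3$ are fixed bump functions with values in $[0,1]$, supported in $(1,2)$, $J$ and $(\frac12,\frac34)$ respectively, and $\int\chi_2\ge|J|/2$. The last condition in \eqref{cone} holds because $\partial v_i/\partial u=Qf_i(x)\asymp Q$. We obtain $\#V_B\gg|J|Q^2\delta_2\cdots\delta_nt^{-s}$, and multiplying by $\delta_1/(2Q)$ gives the claim.

The notion of a cone weight is symmetric in the coordinates. Indeed, after a permutation, the cone $F_2=\dots=F_n=0$ is the cone over another standard curve, with defining functions $\widetilde F_j$. These are homogeneous of degree one and vanish on the cone. Since
\[
v/Q=\big(u,\,ux,\,uf_2(x)-F_2/Q,\dots,uf_n(x)-F_n/Q\big),
\]
the function $\widetilde F_j(v)=Q\widetilde F_j(v/Q)$ is smooth in $(u,x,F_2,\dots,F_n)$, with derivatives bounded independently of $Q$. The same is true of the other new coordinates and of the inverse change of variables, so \eqref{cone} is preserved.

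Let $w$ be large and fixed, and put
\[
W=\prod_{p\le w}p,\qquad\theta=\frac{\varphi(W)}W\Lambda'.
\]
Fix $b\in\{1,\dots,W\}^{n+1}$ with $(b_i,W)=1$ for $i\in T$. Give each $v\equiv b\pmod W$ the mass
\[
\pi(v)=W^{n+1}\Phi(v)\Big/\int\Phi .
\]
The total mass is $1+o(1)$, by Lemma \ref{equi} below. We split the sum in Proposition \ref{count} according to $b$ and replace the factors $\theta$ by $1$ one at a time. By symmetry, it then suffices to prove that
\begin{equation}\label{goal}
\lim_{w\to\infty}\limsup_{Q\to\infty}\max_b\Big|\sum_v\pi(v)G(v)\Big|=0,\qquad G(v)=(\theta(v_0)-1)\prod_{i=1}^n\theta_i(v_i).
\end{equation}
Here $(b_0,W)=1$, and for each $i$ either $\theta_i=1$, or $\theta_i=\theta$ and $(b_i,W)=1$. In this section, constants in error terms that tend to zero with $Q$ may depend on $w$.

\subsection{Shifts along the cone}
For $1\le i,j\le n$ put $g_{ij}=f_j-f_if_j'/f_i'$. The vector
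\[
(1,g_{i1},\dots,g_{in})=(1,f)-\frac{f_i}{f_i'}(0,f')
\]
is tangent to the cone and has $i$-th coordinate zero. Write $g_i=(g_{ij})_{j\ne i}$ and $g_0=(f_2',\dots,f_n')$.

\begin{lemma}\label{small}
For $0\le i\le n$, $k\in\Z^{n-1}\setminus\{0\}$, $\beta\in\R$ and $0<\lambda\le1$,
\[
|\{x\in I:\|k\cdot g_i(x)-\beta\|\le\lambda\}|\ll\lambda^{1/n}.
\]
\end{lemma}

\begin{proof}
We have $g_{ij}'=-f_i(f_j'/f_i')'$. Since $f$ is standard, it follows for every $i$ that the components of $g_i'$ have non-zero Wronskian. By compactness, $I$ splits into $O(1)$ intervals, on each of which some derivative of $k\cdot g_i'$ of order at most $n-2$ has size $\gg|k|$. So $k\cdot g_i'$ has $O(1)$ zeros, and the set where $|k\cdot g_i'|\le\sigma|k|$ has measure $O(\sigma^{1/(n-1)})$. The range of $k\cdot g_i$ has length $O(|k|)$, so a change of variable shows that the rest of $I$ contributes $O(\lambda/\sigma)$. Take $\sigma=\lambda^{(n-1)/n}$.
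\end{proof}

Let $L=\lfloor Q^{2/5}\rfloor$ and $\eta=Q^{-3c}$. Fix a smooth $\chi_0\ge0$ supported in $[-1,1]$ with integral $1$. A \emph{shift of type $i$} is a vector $h\in\Z^{n+1}$ with $1\le h_0\le L$ and $h_i=0$. For $x\in I$ we give it the mass
\[
\pi_{i,x}(h)=\frac1L\prod_{j\ne0,i}\frac1\eta\,\chi_0\Big(\frac{h_0g_{ij}(x)-h_j}{\eta}\Big).
\]
Consider configurations consisting of a point $v$ and at most $2n$ shifts $h^r$ of prescribed types $i_r$. Let $\E$ denote summation over configurations with the weight
\[
\pi(v)\prod_r\pi_{i_r,v_1/v_0}(h^r).
\]
We call $v_0$ and the $h^r_0$ the \emph{outer} variables. The \emph{inner} variables are the integers $(v_j-b_j)/W$ with $j\ge1$, and $h_j^r$ with $j\ne0,i_r$. We collect the inner variables in a vector $\mathbf m$.

Let $\E_0$ denote summation over the outer variables with a product weight: each $h_0^r$ is uniform in $\{1,\dots,L\}$, and the value $q\equiv b_0\pmod W$ of $v_0$ has mass $W\int_{v_0=q}\Phi\big/\int\Phi$. These masses are $O(W/Q)$ by \eqref{cone}, and their sum is $1+o(1)$.

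\subsection{Estimation of exponential sums}
The next lemma shows that the outer variables are nearly independent, and that the inner variables are then equidistributed to small moduli.

\begin{lemma}\label{equi}
Let $\Theta$ be a function of the outer variables with $|\Theta|\le1$. Let $\beta$ be a rational vector with denominator $d\le Q^{O(c)}$. Then
\[
\E\,\Theta\, e(\beta\cdot\mathbf m)=1_{\beta\text{ integral}}\,\E_0\Theta+O\big(Q^{-1/(10n)+O(c)}\big).
\]
\end{lemma}

\begin{proof}
Write $q=v_0$ and $a=v_1$, and let $\beta_1$ be the component of $\beta$ belonging to $a$. Apply Poisson summation to all the other inner variables. This produces a frequency $k\in(dW)^{-1}\Z^{n-1}$ for $(v_2,\dots,v_n)$, and a frequency $l_r\in d^{-1}\Z^{n-1}$ for each shift. Modulo integers, $Wk$ and the $l_r$ agree with the corresponding parts of $\beta$. Frequencies larger than $Q^{4c}$ are negligible by \eqref{cone} and the smoothness of $\chi_0$. We are left with $Q^{O(c)}$ sums
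\[
U=\sum_{a\equiv b_1\,(W)}\widehat\Psi\Big(\frac qQ,\frac aq;k\Big)\,
e\Big(\frac{\beta_1a}W+q\sum_{j\ge2}k_jf_j\Big(\frac aq\Big)+\sum_rh_0^r\,l_r\cdot g_{i_r}\Big(\frac aq\Big)\Big),
\]
with bounded coefficients. Here $\widehat\Psi$ is the Fourier transform in the last $n-1$ variables.

A term with $k=0$, all $l_r=0$ and $\beta_1\in\Z$ occurs exactly when $\beta$ is integral. It gives the main term when the sum over $a$ is replaced by an integral. As $\int\Phi\gg Q^{2-c}$, it suffices to show in all other cases that the mean of $|U|$ over the $h_0^r$ is $\ll Q^{1-1/(10n)+O(c)}$.

Suppose that $l_r\ne0$ for some $r$, and write $g=l_r\cdot g_{i_r}$. Expanding the square and summing a geometric series, we find that the mean of $|U|^2$ over $h_0^r$ is
\[
\ll Q^2L^{-1/2}+\#\{(a,\tilde a):\|g(a/q)-g(\tilde a/q)\|\le L^{-1/2}\}.
\]
On an interval of length $1/q$ the function $g$ varies by less than $L^{-1/2}$. So Lemma \ref{small}, applied to $dl_r$, bounds the count by $O(Q^2(dL^{-1/2})^{1/n})$. This is enough.

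Suppose now that all $l_r$ vanish. Split the sum into blocks of about $Q^{1/3}$ consecutive terms. On the block containing $a=qx$, the amplitude is constant and the phase is linear, up to errors $O(Q^{-1/3+O(c)})$. The step of the phase is $\beta_1+Wk\cdot g_0(x)$. So the block contributes $O(Q^{1/6})$ unless
\[
\|\beta_1+Wk\cdot g_0(x)\|\le Q^{-1/6}.
\]
If $k=0$, then $\beta_1\notin\Z$ and this never happens. If $k\ne0$, it happens for a proportion $O((dQ^{-1/6})^{1/n})$ of the blocks, by Lemma \ref{small}. This is enough as well.
\end{proof}

We now insert shifts into \eqref{goal}. Take one shift $h^i$ of each type and put $h=h^1+\dots+h^n$. We claim that
\begin{equation}\label{insert}
\sum_v\pi(v)G(v)=\E\,G(v+Wh)+o(1).
\end{equation}
Since $G\ll(\log Q)^{n+1}$, we may alter the weights on the right by a negative power of $Q$ in total. Write $v^*=v+Wh$, $x=v_1/v_0$ and $x^*=v_1^*/v_0^*$. We make three alterations.

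First, $x-x^*\ll L/Q$. So replacing $x$ by $x^*$ changes $\prod_i\pi_{i,x}(h^i)$ by $O(L^{-n}Q^{-1/5+O(c)})$. For each $v$, only $O(L^n)$ tuples of shifts are affected.

Next, if $\prod_i\pi_{i,x^*}(h^i)\ne0$, then $h$ is within $O(\eta)$ of a vector annihilated by every $\nabla F_j(v^*)$. Hence $F_j(v)-F_j(v^*)\ll\eta+L^2/Q$, and so
\[
\Phi(v)-\Phi(v^*)\ll Q^{-2c}\Phi^*(v^*),
\]
where $\Phi^*$ is a cone weight with a fixed $\Psi^*$ of slightly larger support. By Lemma \ref{equi} for $\Phi^*$, replacing $\pi(v)$ by $\pi(v^*)$ costs $O(Q^{2-2c}/\int\Phi)=O(Q^{-c})$.

Finally, summing over the shifts leaves $\sum\pi(v^*)G(v^*)P(x^*)$, where $P(x)$ is the product of the total masses of the $\pi_{i,x}$. Lemma \ref{equi} with $2n$, $n$ and no shifts gives
\[
\sum\pi(v^*)(P(x^*)-1)^2\ll Q^{-1/(10n)+O(c)}.
\]
So $P$ may be replaced by $1$, which proves \eqref{insert}.

\subsection{Application of the Cauchy--Schwarz inequality}
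Fix a smooth $\chi:\R\to[0,1]$ supported in $[-1,1]$ with $\chi(0)=1$. For $z\ge2$ define the sieve weight
\begin{equation}\label{nu}
\nu_z(m)=\Big(\sum_{d\mid m}\mu(d)\chi\Big(\frac{\log d}{\log z}\Big)\Big)^2 .
\end{equation}
It equals $1$ at primes exceeding $z$. It is a sum of at most $z^4$ additive characters, with denominators at most $z^2$ and bounded coefficients.

\begin{lemma}[Goldston--Y\i ld\i r\i m, Green--Tao]\label{GY}
Let $\ell_1,\dots,\ell_k$ be distinct non-zero linear forms with coefficients in $\{0,1\}$, and let $b'_1,\dots,b'_k$ be coprime to $W$. If $z$ is large in terms of $w$, then the periodic function $\prod_r\nu_z(W\ell_r+b'_r)$ has mean value
\[
\ll\Big(\frac{W}{\varphi(W)\log z}\Big)^k,
\]
with a constant independent of $w$. Also, $\nu_z$ has mean value $O(1/\log z)$.
\end{lemma}

\begin{proof}
This follows from \cite[Theorem D.3]{GT}. The local factors for the first statement are $(p/(p-1))^k$ for $p\le w$. For $p>w$ they are $1+O(p^{-2})$, because the $\ell_r$ are pairwise independent modulo $p$.
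\end{proof}

Take $z=Q^c$. Put $\varrho_i=1$ if $\theta_i=1$, and $\varrho_i=\frac{\varphi(W)}W(\log z)\nu_z$ otherwise. Then $\theta_i\ll\varrho_i$ on integers of size $\asymp Q$, with a constant independent of $w$.

For $0\le i\le n$, consider configurations with two shifts $h^{r,0},h^{r,1}$ of each type $r\le i$ and one shift $h^r$ of each type $r>i$. For $\omega\in\{0,1\}^i$ put
\[
v^\omega=v+W\sum_{r\le i}h^{r,\omega_r}+W\sum_{r>i}h^r,
\]
and define
\[
T_i=\E\prod_\omega(\theta(v_0^\omega)-1)\ \prod_{1\le r\le i}\ \prod_{\omega:\,\omega_r=0}\varrho_r(v_r^\omega)\ \prod_{r>i}\prod_\omega\theta_r(v_r^\omega).
\]
Then $T_0$ is the main term on the right of \eqref{insert}. In $T_{i-1}$, the factors $\theta_i(v_i^\omega)$ do not depend on the shift of type $i$. We majorise them by $\varrho_i$ and apply the Cauchy--Schwarz inequality, keeping the sum over that shift inside. This gives
\[
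T_{i-1}^2\ll T_i\cdot\E\prod_{\omega\in\{0,1\}^{i-1}}\varrho_i(v_i^\omega).
\]
For $r\ge1$, the number $(v_r^\omega-b_r)/W$ is a form in the inner variables with coefficients in $\{0,1\}$. The forms in the last product are distinct. So are those that occur in the factors $\varrho_r$ of $T_n$. We expand the sieve weights into characters and apply Lemmas \ref{equi} and \ref{GY}. This shows that $T_{i-1}^2\ll T_i$ for each $i$, and that
\begin{equation}\label{outer}
T_0^{2^n}\ll T_n\ll\Big|\E_0\prod_{\omega\in\{0,1\}^n}(\theta(v_0^\omega)-1)\Big|+o(1),
\end{equation}
with constants independent of $w$.

\subsection{Completion of the proof}
We write $U^n(x,x+Y]$ for the Gowers norm on an interval, normalised so that the function $1$ has norm $1$.

\begin{lemma}[Matom\"aki--Radziwi\l\l--Shao--Tao--Ter\"av\"ainen]\label{gowers}
Fix $\sigma,A>0$. Let $X$ be large in terms of $w$, and let $X^{1/3+\sigma}\le Y\le X^{1-\sigma}$. For $x\in[X,2X]$ outside a set of measure $O(X(\log X)^{-A})$,
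\[
\max_{\substack{1\le b\le W\\(b,W)=1}}\Big\|\frac{\varphi(W)}W\Lambda(W\cdot+b)-1\Big\|_{U^n(x,x+Y]}=o_{w\to\infty}(1).
\]
\end{lemma}

\begin{proof}
See \cite[Theorem 1.3(i)]{MRSTT}.
\end{proof}

Fix $v_0=q$. Let $G_q(u)=\theta(q+Wu)-1$ for $0<u\le nL$, and extend $G_q$ by zero to $\Z/3nL\Z$. Up to a constant factor, the mean over the shifts in \eqref{outer} is the $2^n$-th power of the box norm of
\[
(u_1,\dots,u_n)\mapsto G_q(u_1+\dots+u_n)\prod_i1_{[1,L]}(u_i).
\]
Multiplication by an indicator function of one variable does not increase a box norm. So this mean is $O(\|G_q\|_{U^n(0,nL]}^{2^n})$.

For all but a proportion $O(Q^{-1/20})$ of the $q$, the interval $(q,q+WnL]$ contains no higher prime power, and then $\Lambda'=\Lambda$ on it. We apply Lemma \ref{gowers} with $X\asymp Q/W$, $Y=nL$ and $A=2^n+1$. For the exceptional $q$ we use $G_q\ll\log Q$. Since each $q$ has mass $O(W/Q)$, the right side of \eqref{outer} tends to zero as $Q\to\infty$ and then $w\to\infty$. This proves \eqref{goal}, and with it Proposition \ref{count} and Theorem \ref{three}(i).

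\section{Proof of Theorem \ref{three}(ii)}

\subsection{Sieving a parallelepiped}

\begin{lemma}\label{sieve}
Let $r\le n$, let $y_0,\dots,y_r$ be independent real linear forms on $\R^{r+1}$, and let $P=\{v:|y_i(v)|\le Y_i\text{ for all }i\}$. Suppose that no non-zero integral linear form equals $\sum\xi_iy_i$ with $|\xi_i|<R/Y_i$ for all $i$. Let $z=R^{1/(2n+2)}$ be large. Then for fixed $C$ and any $T\subseteq\{0,\dots,r\}$,
\[
\sum_{v\in CP\cap\Z^{r+1}}\prod_{i\in T}\nu_z(v_i)\ll_C\frac{\operatorname{vol}P}{(\log z)^{|T|}}.
\]
\end{lemma}

\begin{proof}
Choose a Schwartz function $\phi\ge1_{[-C,C]}$ whose Fourier transform is supported in $(-1,1)$. Majorise $1_{CP}$ by $\prod_i\phi(y_i/Y_i)$ and expand the weights \eqref{nu}. We get sums over lattices defined by $e_i\mid v_i$ for $i\in T$, where $e_i\le z^2$. The dual of such a lattice lies in $(\prod e_i)^{-1}\Z^{r+1}$, and $\prod e_i\le R$. By hypothesis, only the zero frequency survives Poisson summation. So the majorised sum equals the integral of the majorant times the $|T|$-th power of the mean value of $\nu_z$. Now use Lemma \ref{GY}.
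\end{proof}

The following nondivergence estimate shows that the hypothesis usually holds.

\begin{lemma}[Bernik--Kleinbock--Margulis]\label{BKM}
Let $0<\delta\le1$, $A>0$ and $T_1,\dots,T_n\ge1$, with $T_1$ the largest. Suppose that $\Pi=\delta AT_2\cdots T_n$ satisfies $\delta^{n+1}<\Pi\le1$. Then the set of $x\in I$ for which
\[
|k_0+k\cdot f(x)|<\delta,\qquad|k\cdot f'(x)|<A,\qquad|k_i|<T_i\quad(1\le i\le n)
\]
has a solution with $k_0\in\Z$ and $k\in\Z^n\setminus\{0\}$ has measure $O(\Pi^{1/((n+1)(2n-1))})$.
\end{lemma}

\begin{proof}
Apply \cite[Theorem 1.4]{BKM} on finitely many intervals covering $I$.
\end{proof}

\subsection{Linearisation}
After relabelling the coordinates and reparametrising, which changes lengths by bounded factors, we may assume that $\delta_1=\min_i\delta_i$ and still $f_1(x)=x$. Put
\[
\Delta=\delta_1Q^{\gamma/2},\qquad\rho=\Delta/Q,\qquad R=Q^{\gamma/(6n+6)}.
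\]
Let $Z_B$ be the set of $x\in I$ for which some non-zero $(k_0,k)\in\Z^{n+1}$ satisfies
\[
|k_0+k\cdot f(x)|<R/Q,\qquad|k\cdot f'(x)|<R/\Delta,\qquad|k_j|<R/\delta_j\quad(2\le j\le n).
\]
These inequalities force $k\ne0$ and $k_1\ll R/\delta_1$. Lemma \ref{BKM} applies with
\[
\Pi=\frac{R^{n+1}}{H(B)Q^{\gamma/2}}\le Q^{-\gamma/4},
\]
and gives $|Z_B|\ll Q^{-\kappa}$.

Cover $K$ by $O(|K|/\rho)$ subintervals of $I$ of length $\rho$. Consider one that contains a point $x_0\notin Z_B$, and put
\[
y_0=v_0,\qquad y_1=v_1-v_0x_0,\qquad y_j=v_j-v_0f_j(x_0)-y_1f_j'(x_0)\quad(j\ge2).
\]
Let $v$ be counted by $M_B(x)$ for some $x$ in this interval. By Taylor's theorem,
\[
y_0\ll Q,\qquad y_1\ll\Delta,\qquad y_j\ll\delta_j+\delta_1+Q\rho^2\ll\delta_j .
\]
Moreover
\[
\sum_{i=0}^nk_iv_i=(k_0+k\cdot f(x_0))\,y_0+(k\cdot f'(x_0))\,y_1+\sum_{j\ge2}k_jy_j,
\]
so the condition $x_0\notin Z_B$ is the hypothesis of Lemma \ref{sieve}. All coordinates of $v$ have size $\asymp Q$. Hence there are $O(Q\Delta\delta_2\cdots\delta_nt^{-s})$ such points $v$. Each is counted on a set of $x$ of measure at most $2\delta_1/Q$. The integral of $M_B$ over our interval is therefore $O(\rho\,m(B))$, and Theorem \ref{three}(ii) follows.

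\section{Proof of Theorem \ref{three}(iii)}

When $E_v$ meets $E_{v'}$, the determinant $qa_1'-q'a_1$ is small. We first estimate exponential sums over the solutions of a determinant equation, and then apply the sieve.

\subsection{Linear phases}
For $m\in\R^4$ write $\det m=m_1m_4-m_2m_3$. The next lemma is a routine application of the delta method \cite{HB}. Twisted sums of this kind underlie the equidistribution theorems of \cite{SV,SSV}.

\begin{lemma}\label{det}
Fix $\phi\in C_c^\infty(\R^4)$ and $\sigma>0$. Let $D\in\Z$ with $0<|D|\le X$, and let $1\le T\le X$. Suppose that $\xi\in\R^4$ satisfies $\max_i\|r\xi_i\|\ge T^2/X$ for all integers $1\le r\le T$. Then
\[
\sum_{m\in\Z^4,\ \det m=D}\phi(m/X)e(\xi\cdot m)\ll X^{2+\sigma}T^{-1/2}.
\]
\end{lemma}

\begin{proof}
By \cite[Proposition 1.2]{MV}, there are functions $p_r(z)\ll1$ such that, for every integer $N$,
\[
1_{N=0}=\sum_{r\le X}\ \sum_{\substack{b\bmod r\\(b,r)=1}}\int_{|z|<(rX)^{-1+\sigma}}p_r(z)\,e\big((b/r+z)N\big)\,dz+O(X^{-10}).
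\]
Take $N=\det m-D$, apply Poisson summation modulo $r$, and put $Z=X^2z$. Our sum is then
\[
\ll1+X^2\sum_{r\le X}r^{-4}\int_{|Z|<X^{1+2\sigma}/r}\ \sum_{k\in\Z^4}|S_r(k)|\,\big|\mathcal I(Z,X(\xi-k/r))\big|\,dZ,
\]
where $\mathcal I(Z,u)=\int\phi(y)e(Z\det y+u\cdot y)\,dy$ and
\[
S_r(k)=\sum_{(b,r)=1}\ \sum_{m\bmod r}e\Big(\frac{b(\det m-D)+k\cdot m}r\Big)=r^2\sum_{(b,r)=1}e\Big(\frac{-bD-\bar b\det k}r\Big).
\]
Weil's bound gives $S_r(k)\ll r^{5/2+\sigma}(D,r)^{1/2}$. Since $\det$ is a non-singular quadratic form, $\mathcal I(Z,u)\ll(1+|Z|)^{-2}$ uniformly in $u$. Integration by parts shows that the terms with $|u|>X^\sigma(1+|Z|)$ are negligible. For given $r$ and $Z$, this leaves $X^{O(\sigma)}$ vectors $k$.

The moduli $r>T$ therefore contribute
\[
\ll X^{2+O(\sigma)}\sum_{r>T}r^{-3/2}(D,r)^{1/2}\ll X^{2+O(\sigma)}T^{-1/2}.
\]
For $r\le T$ the hypothesis gives $|X(\xi-k/r)|\ge T$ for every $k$. So only the range $1+|Z|\ge TX^{-\sigma}$ matters, and these moduli contribute $O(X^{2+O(\sigma)}T^{-1})$. As $\sigma$ is arbitrary, the lemma follows.
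\end{proof}

\subsection{Curved phases}
Fix smooth majorants $\chi_1$ of $1_{[1,2]}$ and $\chi_2$ of $1_J$, compactly supported in $(0,\infty)$ and $\operatorname{int}(I)$ respectively, with $\int\chi_2\le2|J|$. For $Q\le Q'\le Q^{1+\gamma}$, let $\sum^{(D)}$ denote summation over the integer solutions of $qa'-q'a=D$ with the weight
\[
\chi_1(q/Q)\,\chi_1(q'/Q')\,\chi_2(a/q).
\]

\begin{lemma}\label{curved}
Let $0<|D|\le Q^{2\gamma}$ and $1\le d\le Q^\gamma$ be integers. Let $G=\sum_{j\ge2}k_jf_j$ and $\widetilde G=\sum_{j\ge2}\tilde k_jf_j$, where the coefficients are integers of size at most $Q^\gamma$, not all zero. For any integral linear form $\ell$,
\[
\sum\nolimits^{(D)}e\Big(\frac{qG(a/q)+q'\widetilde G(a'/q')+\ell(q,a,q',a')}d\Big)\ll_J Q^{1-\gamma/2}Q'.
\]
\end{lemma}

\begin{proof}
We suppose that $G\ne0$. If $G=0$, the same argument applies to the primed variables. Put $\rho=Q^{-2/3}$. The sum equals $\rho^{-1}\int_I U(x)\,dx$, where $U(x)$ is the same sum with the extra factor $\chi_0((a/q-x)/\rho)$.

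A pair $(q,a)$ with greatest common divisor $g$ occurs only if $g\mid D$, and then with $O(gQ'/Q)$ pairs $(q',a')$. There are $O(\rho Q^2/g^2)$ such pairs $(q,a)$ in $U(x)$. So $U(x)$ has $O(\rho Q^{1+o(1)}Q')$ terms, and we may discard a set of $x$ of measure $O(Q^{-\gamma})$.

By Dirichlet's theorem there are coprime $r,b$ with $1\le r\le Q^{1/3}$ and $|rx-b|\le Q^{-1/3}$. After discarding such a set, we may assume that
\begin{equation}\label{goodx}
r>Q^{1/3-\gamma}\qquad\text{and}\qquad\|hG'(x)\|>Q^{-1/4}\quad(1\le h\le Q^{10\gamma}).
\end{equation}
Indeed, by Lemma \ref{small} the second condition fails on a set of measure $O(Q^{10\gamma-1/(4n)})$.

Choose $\tilde r,\tilde b$ with $r\tilde b-b\tilde r=1$ and $0\le\tilde r<r$. Then $\tilde rx-\tilde b\ll Q^{-1/3+\gamma}$. Substitute
\[
(q,a)=m_1(r,b)+m_2(\tilde r,\tilde b),\qquad(q',a')=m_3(r,b)+m_4(\tilde r,\tilde b).
\]
The equation becomes $\det m=D$. Both $a/q$ and $a'/q'$ are $x+O(\rho)$, so
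\[
m\ll X:=Q^{2/3+2\gamma}.
\]
With $\beta=G'(x)$ and $\alpha=G(x)-x\beta$, we have $qG(a/q)=q\alpha+a\beta+O(Q^{-1/3+2\gamma})$. The primed term is linearised in the same way. These errors contribute acceptably.

The weight in $U(x)$ may be regarded as a compactly supported function, with bounded derivatives, of
\[
\frac qQ,\qquad\frac{a-qx}{Q\rho},\qquad\frac{q'}{Q'},\qquad\frac{a'-q'x}{Q'\rho}.
\]
Here we have added a cutoff in the last variable, which equals $1$ on all solutions. We also insert a fixed cutoff $\phi(m/X)$ equal to $1$ on the support. Then we expand the weight as a Fourier integral in the four displayed variables. Its transform has bounded $L^1$ norm, and frequencies above $Q^\gamma$ are negligible. We arrive at sums of the type in Lemma \ref{det}, in which
\[
d\xi_1\equiv r\alpha+b\beta+O(Q^{-2/3+3\gamma}),\qquad d\xi_2\equiv\tilde r\alpha+\tilde b\beta+O(Q^{-2/3+3\gamma})\pmod1 .
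\]

Take $T=Q^{10\gamma}$. Suppose that $\|h\xi_1\|$ and $\|h\xi_2\|$ are both less than $T^2/X$ for some $1\le h\le T$. Then $h(r\alpha+b\beta)$ and $h(\tilde r\alpha+\tilde b\beta)$ are within $O(Q^{-2/3+19\gamma})$ of integers. Since
\[
\beta=r(\tilde r\alpha+\tilde b\beta)-\tilde r(r\alpha+b\beta),
\]
we get $\|h\beta\|\ll Q^{-1/3+19\gamma}$, contrary to \eqref{goodx}. So Lemma \ref{det} applies, and bounds each sum by $X^{2+o(1)}T^{-1/2}=\rho Q^{2-\gamma+o(1)}$. Integrating over $x$ completes the proof.
\end{proof}

\subsection{Completion of the proof}
Write $a=a_1$ and $a'=a_1'$. If $v\ne v'$ and $E_v$ meets $E_{v'}$, then $D=qa'-q'a$ satisfies
\[
0<|D|\le D_0:=2QQ'\max\Big(\frac{\delta_1}Q,\frac{\delta_1'}{Q'}\Big).
\]
By \eqref{delta1}, $Q^{\eps/2}\le D_0\le Q^{2\gamma}$. The intersection has length at most $\min(\delta_1/Q,\delta_1'/Q')$. So it suffices to show that the number $\mathcal N$ of pairs in $V_B\times V_{B'}$ with $0<|D|\le D_0$ satisfies
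\begin{equation}\label{pairs}
\mathcal N\ll|J|\,D_0QQ'\,t^{-2s}\prod_{j\ge2}\delta_j\delta_j'.
\end{equation}

Let $R=Q^{\eps/5}$ and $z=R^{1/(2n+2)}$. Put $\nu^{(i)}=\nu_z$ for $i\in S\cup\{0\}$, and $\nu^{(i)}=1$ otherwise. Fix $\chi_3\in C_c^\infty(\R)$ with $\chi_3\ge1_{[0,1]}$, and set
\[
U_j(y)=\sum_{m\in\Z}\chi_3\Big(\frac{y-m}{\delta_j}\Big)\nu^{(j)}(m).
\]
Define $\widetilde U_j$ in the same way with $\delta_j'$. Then
\[
\mathcal N\le\sum_{0<|D|\le D_0}\sum\nolimits^{(D)}\nu^{(0)}(q)\nu^{(1)}(a)\nu^{(0)}(q')\nu^{(1)}(a')\prod_{j\ge2}U_j\big(qf_j(a/q)\big)\widetilde U_j\big(q'f_j(a'/q')\big).
\]
By Poisson summation, $U_j(y)$ is, up to a negligible error, a sum of $Q^{O(c)}$ terms $e(ky)$ with bounded coefficients. Each $k$ is a rational number of height $Q^{O(c)}$. The constant term is $\delta_j\int\chi_3$ times the mean value of $\nu^{(j)}$. The same holds for $\widetilde U_j$.

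Consider the terms in which some frequency is non-zero. We expand the four remaining sieve weights into additive characters and apply Lemma \ref{curved}. These terms contribute $O_J(D_0QQ'Q^{-\gamma/2+O(c)})$, which is acceptable in \eqref{pairs} for large $Q$.

For the constant terms, put $s_1=1+|S\cap\{1\}|$. By Lemma \ref{GY}, it remains to prove that
\begin{equation}\label{last}
\sum_{0<|D|\le D_0}\sum\nolimits^{(D)}\nu^{(0)}(q)\nu^{(1)}(a)\nu^{(0)}(q')\nu^{(1)}(a')\ll|J|\,D_0QQ'\,t^{-2s_1}.
\end{equation}
For fixed $(q,a)$, the point $(q',a')$ lies in a parallelogram
\[
q'\ll Q',\qquad a'-q'a/q\ll D_0/Q .
\]
If the hypothesis of Lemma \ref{sieve} holds for it, then the sum over $(q',a')$ is $O(D_0Q'Q^{-1}t^{-s_1})$. Expanding the divisor sums and counting lattice points also gives
\[
\sum_{q,a}\chi_1(q/Q)\chi_2(a/q)\nu^{(0)}(q)\nu^{(1)}(a)\ll|J|Q^2t^{-s_1}.
\]
So these pairs $(q,a)$ contribute an acceptable amount to \eqref{last}.

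If the hypothesis fails, then there are integers $k_0,k_1,l$ with
\[
k_0q+k_1a=l,\qquad 0<|k_1|<RQ/D_0,\qquad l\ll R .
\]
Given $k_1$, $a$ and $l$, the number $q$ divides the non-zero integer $l-k_1a$. So there are $O(Q^{2+o(1)}R^2/D_0)$ such pairs $(q,a)$. Each occurs with $O(D_0Q'/Q)$ pairs $(q',a')$, by the count at the start of the proof of Lemma \ref{curved}. The sieve weights are $Q^{o(1)}$. These pairs therefore contribute
\[
\ll Q^{1+o(1)}Q'R^2\ll D_0QQ'Q^{-\eps/20}.
\]
This proves \eqref{last} and Theorem \ref{three}(iii). The proofs of Theorems \ref{mult} and \ref{weighted} are complete.

\section{Remarks and open questions}

\begin{enumerate}
\item The assumption $\mathcal M\subset(0,\infty)^n$ only serves to make the numerators positive. It can be dropped if negatives of primes are allowed. In particular, Theorem \ref{mult} with $S=\emptyset$ shows that almost every point $y$ of any smooth nondegenerate manifold satisfies
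\[
\liminf_{p\to\infty}\ p\,(\log p)^{n-1}(\log\log p)\,\|py_1\|\cdots\|py_n\|=0,
\]
where $p$ runs over the primes.

\item We have not proved the divergence statement for equal weights $\psi_1=\dots=\psi_n$. Theorem \ref{weighted}(i) shows that divergence of \eqref{wseries} is necessary for all weights, and we expect it to be sufficient as well. We have not optimised $c_0$. Equal weights will need a new idea, because in that range our shifts along the cone are no longer available.

\item Lines are not covered. On a line the functions $g_i$ are constant, so Lemma \ref{small} fails. It would be interesting to find Diophantine conditions on an affine subspace under which Theorem \ref{mult} remains true.
\end{enumerate}

\end{document}
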